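\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theoremA}{Theorem}
\theoremstyle{definition}
\newtheorem{sub}[equation]{}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Fil}{Fil}
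\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}

\title[Crystalline deformation rings in minimal regular weight]
{On the singularities of crystalline deformation rings in minimal regular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\bQ_p$ be a finite extension with ramification index $e$, and suppose $p>ed(d-1)$. We prove that every non-zero $d$-dimensional crystalline deformation ring of $G_K$ with Hodge--Tate weights $0,\ldots,d-1$ is a normal Gorenstein domain with normal special fibre. Nothing is assumed about the residual representation. The proof degenerates a local model for Breuil--Kisin modules to a component of an affine Springer fibre, and deduces from Haiman's $n!$ theorem that this component is Cohen--Macaulay.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K/\bQ_p$ be a finite extension with ramification index $e$ and absolute Galois group $G_K$. Let $\cO$ be the ring of integers in a finite extension of $\bQ_p$ containing all conjugates of $K$, with uniformiser $\varpi$ and residue field $\bF$. Fix a continuous representation $V_\bF$ of $G_K$ on an $\bF$-vector space of dimension $d\geq2$. By \cite{Kis08} its framed deformation ring has a unique reduced $\cO$-flat quotient $R$ whose $\overline{\bQ}_p$-points are the crystalline lifts with Hodge--Tate weights $0,1,\ldots,d-1$ at every embedding of $K$.\footnote{The cyclotomic character has weight $-1$.}

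This is the minimal regular weight. It is the weight attached to cohomology with constant coefficients, and the singularities of $R$ govern what patching can prove in that setting. If $R$ is a domain then an automorphy lifting argument has no choice of component to make at $p$. The Cohen--Macaulay property is the local input used to turn an identification of deformation rings with Hecke algebras after inverting $p$ into an integral one, see \cite{Sno18}. We establish both properties.

\begin{theoremA}
Suppose $p>ed(d-1)$. Then, for every $V_\bF$, either $R=0$ or both $R$ and $R/\varpi$ are normal Gorenstein domains.
\end{theoremA}

When $e=1$, Fontaine--Laffaille theory shows that $R$ is formally smooth \cite{CHT08}. For $e>1$ it is singular in general (Example~\ref{nilcone}), and one studies it through Kisin's partial resolution by a moduli space of Breuil--Kisin modules. For $d=2$ Kisin \cite{Kis09} proved that this resolution is normal, using the local models of \cite{PR03}. For $d=3$, $p\geq5$ and $3\mid e$, Bartlett--Le Hung--Levin \cite{BLL26} proved that a refinement of it is normal, with reduced Cohen--Macaulay special fibre. Their proof uses that $(2,1,0)$ is quasi-minuscule, and they point out that normality of Kisin's resolution is not known in general. In arbitrary dimension $R/\varpi$ is known to be generically reduced when $p>d$ \cite{BCGNT}. To our knowledge neither normality nor the Cohen--Macaulay property was known, for arbitrary $V_\bF$, for any $d\geq4$ and $e\geq2$.

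In our range Kisin's resolution is an isomorphism. The theorem therefore answers the normality question in minimal regular weight, in every dimension, when $p>ed(d-1)$. Unlike the results of \cite{Kis09,BLL26}, it says nothing when $e$ is large compared with $p$.

The proof runs through two degenerations. The first, due to Bartlett \cite{Bar24}, takes a product of $e$ flag varieties to a space of lattices stable under $u^e\frac{d}{du}$. The difficulty is that equations for the flat limit are not known, and we do not look for them. In Section~\ref{lattices} we show that the limit is supported on a single variety $C$, and that it equals $C$ as a scheme provided $C$ is normal.

The second degeneration replaces $\frac{d}{du}$ by $\epsilon\frac{d}{du}+s$, with $s$ a regular diagonal matrix, and lets $\epsilon$ tend to zero. Degenerations of this kind to affine Springer fibres appear in \cite{FL23}. In Section~\ref{hilbert} we identify a vector bundle over the limit with a variety of points on a reducible plane curve. We then exhibit the structure sheaf of this variety as a direct summand of a Cohen--Macaulay sheaf coming from Haiman's isospectral Hilbert scheme \cite{Hai01}. The summand is a case of a construction of Arinkin \cite{Ari13}; what matters here is that it is generated by one section. It follows that $C$ is normal and Gorenstein.

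In Section~\ref{applications} we compare $R/\varpi$ with $C$. We use the moduli space of Breuil--Kisin modules with a Galois condition constructed in \cite{Bar20} and, as in that paper, we convert a bound on tangent spaces into an equality by means of Kisin's dimension formula.

\section{Lattices stable under a differential operator}\label{lattices}

\subsection{The main component}

\begin{sub}
Fix $d\geq2$ and $e\geq1$, and set
$$
h=d-1,\qquad c=eh,\qquad \delta=ed(d-1)/2,\qquad n=dc=2\delta.
$$
For a ring $B$ put $\Lambda_B=B[u]^d$; we omit $B$ when it is clear. The derivation $\partial=\frac{d}{du}$ acts on $\Lambda_B$ coordinatewise.
\end{sub}

\begin{definition}\label{Y}
Let $A$ be a ring and $E\in A[u]$ monic of degree $e$. Let $\Gr_E$ be the projective $A$-scheme whose $B$-points are the $B[u]$-modules $E^h\Lambda_B\subset L\subset\Lambda_B$ with $\Lambda_B/L$ projective of rank $\delta$ over $B$. For $D=\epsilon\partial+s$, with $\epsilon\in A$ and $s\in\Mat_d(A)$, let $Y(E,D)\subset\Gr_E$ be defined by the following conditions.
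\begin{enumerate}
\item[(a)] For $1\leq j\leq d$, the $j\times j$ minors of any $j$ elements of $L$ are divisible by $E^{j(j-1)/2}$.
\item[(b)] $E\cdot D(L)\subset L$.
\end{enumerate}
\end{definition}

Both conditions are closed. Indeed (a) can be tested on a finite set of generators of $L$, and (b) asks that a subbundle of $\Lambda_B/E^h\Lambda_B$ be stable under a $B$-linear operator.

\begin{sub}
Suppose $A=k$ is a field and $E=u^e$. We then freely replace lattices by their $u$-adic completions. A field-valued point of $\Gr_E$ can be written $gu^\nu\Lambda$, where $g$ is an invertible matrix of power series, $u^\nu=\operatorname{diag}(u^{\nu_i})$, and $0\leq\nu_1\leq\ldots\leq\nu_d\leq c$. We call $\nu$ its type. Condition (a) says that
\begin{equation}\label{bj}
b_j:=\nu_1+\ldots+\nu_j-ej(j-1)/2\geq0
\end{equation}
for all $j$. Note that $b_0=b_d=0$. All the $b_j$ vanish exactly when $\nu$ equals $\nu^\circ:=(0,e,\ldots,c)$.

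Call $D$ \emph{admissible} if either $D=s$ is diagonal with distinct entries $s_1,\ldots,s_d$, or $D=\partial$ and $k$ has characteristic $0$ or $>c$.
\end{sub}

The next proposition is proved by the usual computation of affine charts, cf.\ \cite{GKM06} for $D=s$ and \cite{LLLM23,Bar24} for $D=\partial$.

\begin{proposition}\label{strata}
Suppose $D$ is admissible. The points of type $\nu^\circ$ form an open subscheme $Y^\circ$ of $Y=Y(u^e,D)$ which is smooth and geometrically irreducible of dimension $\delta$. Its complement has dimension $\leq\delta-2$.
\end{proposition}

\begin{proof}
We may assume $k$ is algebraically closed. For $\nu$ satisfying \eqref{bj} let $U_\nu$ be the affine space of lower unitriangular matrices $g$ whose entries $g_{ij}$, for $i>j$, are polynomials of degree $<\nu_i-\nu_j$. Over any $k$-algebra, column reduction replaces a lower unitriangular matrix of power series $g$ by a unique element of $U_\nu$ without changing $gu^\nu\Lambda$. In particular $g\mapsto gu^\nu\Lambda$ is a monomorphism $U_\nu\to\Gr_E$. Let $V_\nu\subset U_\nu$ be the preimage of $Y$.

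Condition (a) holds on $U_\nu$. If $\Theta=g^{-1}D(g)$ then, since $u^e\partial$ preserves $u^\nu\Lambda$, condition (b) reads
$$
\Theta_{ij}\equiv0\pmod{u^{\nu_i-\nu_j-e}}\qquad\text{whenever }\nu_i-\nu_j>e.
$$
Up to terms involving only the $g_{i'j'}$ with $i'-j'<i-j$, the entry $\Theta_{ij}$ equals $(s_i-s_j)g_{ij}$ if $D=s$, and $\partial g_{ij}$ if $D=\partial$. For $e<m\leq c$ both operators map the polynomials of degree $<m$ onto $k[u]/u^{m-e}$. Solving in order of increasing $i-j$ shows that $V_\nu$ is an affine space with
\begin{equation}\label{dimV}
\dim V_\nu=\sum_{i>j}\min(e,\nu_i-\nu_j).
\end{equation}
For a permutation matrix $w$ let $V_{\nu,w}$ be defined in the same way using $wgu^\nu\Lambda$. It has the same description, because $w^{-1}Dw$ is admissible.

Every $L=g_0u^\nu\Lambda\in Y(k)$ lies in some $V_{\nu,w}$. To see this, choose $w$ so that the leading principal minors of $w^{-1}g_0$ are units. Then $w^{-1}g_0=gb$ with $g$ lower unitriangular and $b$ upper triangular, and $b$ preserves $u^\nu\Lambda$.

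Suppose $\nu\neq\nu^\circ$, and let $j_1\leq j_2$ be the first and last indices at which $b_j$ is maximal. Then $0<j_1\leq j_2<d$. Since
$$
\nu_{j+1}-\nu_j=e+b_{j+1}-2b_j+b_{j-1},
$$
this gap is $\leq e-1$ for $j=j_1$ and for $j=j_2$, and it is $\leq e-2$ if $j=j_1=j_2$. Thus \eqref{dimV} is at most $\delta-2$.

Now take $\nu=\nu^\circ$, so that \eqref{dimV} equals $\delta$. We claim $V_\nu\to Y$ is an open immersion. Let $B$ be an Artin local $k$-algebra with residue field $k$, and suppose $L\in Y(B)$ reduces to $\overline gu^\nu\Lambda$ with $\overline g\in V_\nu(k)$. Then $L$ is generated by the columns of a lift $X$ of $\overline gu^\nu$. By (a) all $j\times j$ minors of $X$ are divisible by $u^{ej(j-1)/2}$, and the leading one is this power of $u$ times a unit of $B[[u]]$. Consider the Gauss decomposition $X=gtg'$ over $B((u))$, with $t$ diagonal and $g,g'$ lower and upper unitriangular. The entries of $g$ and $g'$ are quotients of minors by the leading minor of the same size, so they lie in $B[[u]]$. Likewise $t\in u^\nu\GL_d(B[[u]])$. Hence $L=gu^\nu\Lambda$ comes from $V_\nu(B)$. The monomorphism $V_\nu\to Y$ is therefore \'etale, which proves the claim.

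So $Y^\circ$ is open and is covered by the open affine spaces $V_{\nu^\circ,w}$. It remains to find a point common to all of them. Let $v=(s_i^{j-1})$ be the Vandermonde matrix, where the $s_i$ are any distinct scalars if $D=\partial$. The lattice $vu^{\nu^\circ}\Lambda$ is stable under both $u^es$ and $u^e\partial$. The leading principal minors of $w^{-1}v$ are non-zero for every $w$, so this lattice is such a point.
\end{proof}

\begin{definition}
For admissible $D$ let $C(D)$ be the scheme-theoretic closure of $Y^\circ$ in $Y$.
\end{definition}

Thus $C(D)$ is a geometrically integral projective variety of dimension $\delta$, smooth in codimension one. Its formation commutes with extension of $k$. By Serre's criterion it is normal if it is Cohen--Macaulay.

\begin{lemma}\label{canonical}
Suppose $k$ is algebraically closed and $D=\partial$ is admissible. Then the canonical bundle of $Y^\circ$ is isomorphic to $\det(\Lambda/L)^{-2}$, where $L$ is the universal lattice.
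\end{lemma}

\begin{proof}
The group $\GL_d$ acts on $Y^\circ$, and the orbit of $u^{\nu^\circ}\Lambda$ is the flag variety $\Fl$. Sending $gu^{\nu^\circ}\Lambda$ to $g(0)u^{\nu^\circ}\Lambda$ is a retraction $Y^\circ\to\Fl$. The chart $V_{\nu^\circ,w}$ is the preimage of a translate of the big cell. On this chart the retraction is a coordinate projection, because the constant terms of the $g_{ij}$ are among the free coordinates. Pullback along the retraction is therefore surjective on Picard groups, so a line bundle on $Y^\circ$ is determined by its restriction to $\Fl$.

Both bundles in question are $\GL_d$-equivariant, so it suffices to compare the characters of the diagonal torus at $u^{\nu^\circ}\Lambda$. On the determinant of the tangent space the character is $\prod_{i>j}(t_i/t_j)^e=\prod t_i^{e(2i-d-1)}$. On $\det(\Lambda/L)^2$ it is $\prod t_i^{e(2i-2)}$. These differ by a character of $\GL_d$.
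\end{proof}

\subsection{Specialisation}

The following is a form of Hironaka's lemma \cite[III.9.12]{Har77}. We shall use it once in equal characteristic and once in mixed characteristic.

\begin{lemma}\label{hironaka}
Let $A$ be a complete discrete valuation ring with residue field $k$. Suppose $E$ reduces to $u^e$, and $D$ reduces to an admissible $\overline D$ with $C(\overline D)$ normal. Let $Z\subset Y(E,D)$ be an integral closed subscheme, flat over $A$, whose generic fibre has dimension $\delta$. Then $Z_k=C(\overline D)$ as schemes.
\end{lemma}

\begin{proof}
The fibre $Z_k$ is a non-empty closed subscheme of $Y(u^e,\overline D)$ of pure dimension $\delta$. By Proposition~\ref{strata} its reduced subscheme is $C(\overline D)$, and it is generically reduced. The local ring of $Z$ at the generic point of $Z_k$ is therefore a discrete valuation ring. So the normalisation $Z'\to Z$, which is finite, is an isomorphism over that point.

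As $Z'_k$ has pure dimension $\delta$ and is finite over $Z_k$, it is irreducible and generically reduced. It has no embedded points since $Z'$ is normal. Hence $Z'_k$ is integral, and the finite birational map $Z'_k\to C(\overline D)$ is an isomorphism. In particular the map from $\cO_Z$ to the pushforward of $\cO_{Z'}$ is surjective modulo the maximal ideal of $A$. Nakayama's lemma shows that $Z'=Z$ along $Z_k$, and so $Z_k=C(\overline D)$.
\end{proof}

\section{The isospectral Hilbert scheme}\label{hilbert}

In this section $k$ is algebraically closed, of characteristic $0$ or $>n$, and $s_1,\ldots,s_d\in k$ are distinct.

\subsection{Points on a reducible curve}

\begin{sub}
Let $H$ be the Hilbert scheme of length $n$ subschemes of $\bA^2=\Spec k[u,y]$. Let $\cB$ be the rank $n$ bundle on $H$ whose fibre at $Z$ is $\Gamma(Z,\cO_Z)$. The isospectral Hilbert scheme $\widetilde H\subset H\times(\bA^2)^n$ is the reduced closed subscheme of those $(Z,(u_\alpha,y_\alpha)_{1\leq\alpha\leq n})$ for which $Z$ has cycle $\sum_\alpha[(u_\alpha,y_\alpha)]$.

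The punctual Hilbert scheme of length $m$ has dimension $m-1$ \cite{Iar77}. Hence the fibre of $\widetilde H\to(\bA^2)^n$ over a tuple containing exactly $r$ distinct points has dimension $n-r$. Over the tuples with $r=n$ this map is an isomorphism.
\end{sub}

\begin{theorem}[Haiman]\label{haiman}
The scheme $\widetilde H$ is irreducible and Cohen--Macaulay of dimension $2n$.
\end{theorem}

This is proved over $\mathbb C$ in \cite[\S3]{Hai01}. That it also holds in characteristic $>n$ is recorded and used in \cite{Gro14,MRV19}.\footnote{Spreading out the statement over $\mathbb C$ gives it in all sufficiently large characteristics. So the statement over $\mathbb C$ alone yields our main theorem for all $p$ sufficiently large in terms of $d$ and $e$.}

\begin{sub}
Let $\Sigma\subset\bA^2$ be the curve defined by
$$
F=\prod_{i=1}^d(y-s_iu^e).
$$
It is smooth where $u\neq0$. Let $\cP$ be the $n$-dimensional affine space of tuples $P=(P_1,\ldots,P_d)$ of monic polynomials of degree $c$ in $u$. Let $\Omega\subset\cP$ be the open subset on which the roots of $P_1\cdots P_d$ are distinct and non-zero. To $P\in\Omega$ attach the $n$ points $(a,s_ia^e)$ of $\Sigma$, where $1\leq i\leq d$ and $P_i(a)=0$. This defines a morphism $\Omega\to H$. Let $\Gamma\subset H\times\cP$ be the closure of its graph, with the reduced structure.
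\end{sub}

\begin{proposition}\label{Gamma}
The variety $\Gamma$ is Cohen--Macaulay.
\end{proposition}

Taking the sign part of a sheaf on $\widetilde H$, and showing that the result is supported on subschemes of the curve, is the method of \cite{Ari13}.

\begin{proof}
Divide $\{1,\ldots,n\}$ into $d$ blocks of size $c$, and let $i(\alpha)$ be the block containing $\alpha$. Let $W\subset\widetilde H$ be cut out by the $n$ equations
$$
y_\alpha=s_{i(\alpha)}u_\alpha^e.
$$
Using the coordinates $u_\alpha$ we view $W$ as a closed subscheme of $H\times\bA^n$.

\emph{Step 1: the components of $W$.} Let $W'$ be an irreducible component, and suppose that at its generic point there are exactly $r$ distinct points among the $(u_\alpha,y_\alpha)$. Its image in $\bA^n$ lies in the $r$-dimensional linear subspace on which $u_\alpha=u_\beta$ whenever the points labelled $\alpha$ and $\beta$ coincide. Hence
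$$
n\leq\dim W'\leq r+(n-r).
$$
By Theorem~\ref{haiman}, $W$ is Cohen--Macaulay of pure dimension $n$. Moreover $W'$ dominates the linear subspace. At the generic point of $W'$ the $r$ points therefore have distinct non-zero $u$-coordinates. Different branches of $\Sigma$ meet only over $u=0$. So at this generic point we have
\begin{equation}\label{generic}
u_\alpha\neq0\text{ for all }\alpha,\qquad u_\alpha\neq u_\beta\text{ if }i(\alpha)\neq i(\beta).
\end{equation}

\emph{Step 2: a cyclic summand.} The group $S=(S_c)^d$ of permutations preserving each block acts on $W$. Its order is invertible in $k$, and $\bA^n/S=\cP$. Let $q\colon W\to H\times\cP$ be the resulting finite map, and let $\mathcal F$ be the summand of $q_*\cO_W$ on which $S$ acts by the sign character. It has depth $n$ at every closed point of its support.

The sign part of $k[u_1,\ldots,u_n]$ is generated over $k[\cP]$ by the product $\Delta$ of the Vandermonde determinants of the blocks. Since $W$ is closed in $H\times\bA^n$, the sheaf $\mathcal F$ is generated by $\Delta$. Hence $\mathcal F\cong\cO_{\Gamma'}$, where $\Gamma'\subset H\times\cP$ is defined by the annihilator of $\Delta$ in $q_*\cO_W$. The scheme $\Gamma'$ is Cohen--Macaulay of pure dimension $n$, and over $\Omega$ it is the graph of $\Omega\to H$. If we show that every generic point of $\Gamma'$ lies over $\Omega$, then $\Gamma'$ is irreducible and generically reduced. It is then integral, and so equal to $\Gamma$.

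\emph{Step 3: the support.} As $\widetilde H$ is reduced, each point $(u_\alpha,y_\alpha)$ defines a section of the universal subscheme over $\widetilde H$. Evaluation at these sections is a map of rank $n$ bundles
$$
\operatorname{ev}\colon\cB|_{\widetilde H}\to\cO_{\widetilde H}^n.
$$
View $F$ as a section of $\cB$. On $W$ we have $\operatorname{ev}(F)=0$, so $F|_W$ is killed by $\det(\operatorname{ev})$, computed in any local basis. Evaluating $1,u,\ldots,u^{n-1}$ shows that $\det(\operatorname{ev})$ divides
$$
\prod_{\alpha<\beta}(u_\alpha-u_\beta)=\pm\Delta\cdot\Delta',\qquad
\Delta':=\prod_{i(\alpha)<i(\beta)}(u_\alpha-u_\beta)\in k[\cP].
$$
Therefore the section $\Delta'F$ of $\cB$ vanishes on $\Gamma'$.

Any component of $\Gamma'$ is $q(W')$ for a component $W'$ of $W$. On the dense open subset of $W'$ where \eqref{generic} holds, $\Delta'$ is invertible. There the subscheme $Z$ is contained in $\Sigma$, and is supported on its smooth locus. A finite subscheme of a smooth curve is determined by its cycle, so $W'\to\bA^n$ is generically injective. Hence $r=n$, and the generic point of $q(W')$ lies over $\Omega$.
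\end{proof}

\subsection{The affine Springer fibre}

\begin{proposition}\label{springer}
The variety $\Gamma$ is isomorphic to the total space of a vector bundle on $C(s)$. In particular $C(s)$ is Cohen--Macaulay and normal.
\end{proposition}

\begin{proof}
Regard $\Lambda=k[u]^d$ as the ring of functions on the normalisation of $\Sigma$. The ring $\cA=k[u,y]/F$ embeds in it by $y\mapsto(s_iu^e)_i$. As a lattice $\cA=vu^{\nu^\circ}\Lambda$, with $v$ the Vandermonde matrix. So $\cA$ contains $u^c\Lambda$ and has colength $\delta$. Condition (b) of Definition~\ref{Y} says that $L$ is an $\cA$-module.

On the $2\delta$-dimensional space $\Lambda/u^c\Lambda$ consider the perfect pairing
$$
\langle a,b\rangle=\text{the coefficient of $u^{c-1}$ in }\sum_i\frac{a_ib_i}{\prod_{l\neq i}(s_i-s_l)}.
$$
We have $\sum_is_i^j/\prod_{l\neq i}(s_i-s_l)=0$ for $0\leq j<h$, and $y^h\in u^c\Lambda$. Hence $\langle\cA,1\rangle=0$. Since $\cA$ is a ring, $\cA/u^c\Lambda$ is isotropic, and so by dimension it is its own orthogonal complement. For $L\in C(s)(B)$ and $P\in\Lambda_B$ it follows that
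$$
PL\subset\cA_B\iff\langle P,L\rangle=0.
$$
Reduction modulo $u^c$ identifies $\cP$ with $\Lambda/u^c\Lambda$. Thus
$$
T=\{(L,P)\in C(s)\times\cP\mid PL\subset\cA\}
$$
is a vector bundle of rank $\delta$ over $C(s)$. In particular it is integral of dimension $n$.

Let $(L,P)\in T(B)$. The entries of $P$ are monic, so $P$ is not a zero divisor in $\Lambda_B$, and $\Lambda_B/PL$ is projective over $B$ of rank $n+\delta$. The kernel $\cA_B/PL$ of its surjection onto $\Lambda_B/\cA_B$ is therefore projective of rank $n$. So the ideal $PL\subset\cA_B$ defines a $B$-point of $H$, and we obtain a morphism
$$
T\to H\times\cP,\qquad(L,P)\mapsto(PL,P).
$$
It is a monomorphism because $P$ is not a zero divisor. It is proper because $T$ is proper over $\cP$. Hence it is a closed immersion.

If $P\in\Omega(k)$ then $P$ is invertible in $k[[u]]^d$. So $L=\{a\in\Lambda\mid Pa\in\cA\}$ is an $\cA$-module of type $\nu^\circ$, and hence a point of $C(s)$. Further, $PL=\cA\cap P\Lambda$ is the ideal of the $n$ points attached to $P$. The image of $T$ therefore contains $\Gamma$. Both are integral of dimension $n$, so they are equal. The last assertion follows from Proposition~\ref{Gamma}.
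\end{proof}

\subsection{Deforming the operator}

\begin{theorem}\label{C}
The variety $C(\partial)$ is normal and Gorenstein.
\end{theorem}

\begin{proof}
Take $A=k[[\epsilon]]$, $E=u^e$ and $D=\epsilon\partial+s$. Over $k((\epsilon))$ consider the truncated exponential
$$
\gamma=\sum_{i<c}\frac{(-su/\epsilon)^i}{i!}.
$$
It is invertible as a matrix of power series, and $D(\gamma)\equiv0$ modulo $u^{c-1}$. Hence $\gamma^{-1}\circ u^eD\circ\gamma=\epsilon u^e\partial$ as operators on $\Lambda/u^c\Lambda$. So $L\mapsto\gamma L$ identifies $Y(u^e,\partial)\otimes_kk((\epsilon))$ with the generic fibre of $Y(u^e,D)$.

Let $Z$ be the closure in $Y(u^e,D)$ of the image of $C(\partial)\otimes_kk((\epsilon))$. By Proposition~\ref{springer} and Lemma~\ref{hironaka} its special fibre is $C(s)$, which is Cohen--Macaulay. As $Z$ is flat and proper over $A$, it is Cohen--Macaulay. The same is then true of its generic fibre, and so of $C(\partial)$. In particular $C(\partial)$ is normal.

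The dualising sheaf of $C(\partial)$ is reflexive. By Lemma~\ref{canonical} it agrees with the line bundle $\det(\Lambda/L)^{-2}$ outside codimension two, so it is invertible.
\end{proof}

\section{Applications to deformation rings}\label{applications}

Return to the notation of the introduction, and assume that $p>n$ and $R\neq0$. Since $n\geq2c$ we have $p>2c$, and in particular $c<p-1$. Let $k_K$ be the residue field of $K$ and $f=[k_K:\bF_p]$. Write $C$ for $C(\partial)$ over $\bF$. By Theorem~\ref{C} it is geometrically normal and Gorenstein. Kisin's dimension formula \cite[3.3.8]{Kis08} gives
\begin{equation*}
\dim R/\varpi=\dim R[\tfrac1p]=d^2+f\delta.
\end{equation*}

\subsection{Breuil--Kisin modules}

\begin{sub}
Fix a uniformiser $\pi$ of $K$ with Eisenstein polynomial $E\in W(k_K)[u]$. Fix also a compatible system $\pi^\flat$ of $p$-power roots of $\pi$, generating $K_\infty/K$. For a complete local Noetherian $\cO$-algebra $B$ with finite residue field put
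$$
\fS_B=(W(k_K)\otimes_{\bZ_p}B)[[u]]=\prod_{\tau\colon W(k_K)\to\cO}B[[u]].
$$
It has a $B$-linear Frobenius $\varphi$ with $\varphi(u)=u^p$. A Breuil--Kisin module of height $\leq h$ is a finite projective $\fS_B$-module $\fM$ with a map $\varphi^*\fM\to\fM$ whose cokernel is killed by $E^h$. Ours will be free of rank $d$. Given a basis, we write $X$ for the matrix of this map and $X^*=E^hX^{-1}\in\Mat_d(\fS_B)$. Changing the basis by $g$ replaces $X$ by $g^{-1}X\varphi(g)$.

As usual $W(k_K)[[u]]$ maps to $A_{\inf}=W(\cO_{\mathbb C_p^\flat})$ by $u\mapsto[\pi^\flat]$. Put $\mu=[\zeta]-1$, where $\zeta$ is a compatible system of primitive $p$-power roots of unity. Write $V_B$ for the representation of $G_K$ induced by a map $R\to B$. By an \emph{integral point} of $R$ we mean an $\cO$-algebra map to the ring of integers in a finite extension of $\cO[\frac1p]$. As $R$ is reduced and $\cO$-flat, an element of $R$ which vanishes at every integral point is zero.
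\end{sub}

We need the following from \cite[\S2.2]{Bar20}, which refines a construction of \cite{Kis08}.

\begin{proposition}[Bartlett]\label{bartlett}
There is a projective $R$-scheme $\cL$ with the following properties.
\begin{enumerate}
\item If $B$ is a local $R$-algebra of finite cardinality, $\cL(B)$ is the set of Breuil--Kisin lattices $\fM$ of height $\leq h$ in the \'etale $\varphi$-module of $V_B|_{G_{K_\infty}}$ such that
\begin{equation}\label{galois}
(\sigma-1)\fM\subset\fM\otimes u\varphi^{-1}(\mu)A_{\inf}\qquad\text{for all }\sigma\in G_K.
\end{equation}
Here $G_K$ acts through $\fM\otimes W(\mathbb C_p^\flat)=V_B\otimes_{\bZ_p}W(\mathbb C_p^\flat)$.
\item Every integral point of $R$ lifts to $\cL$, the lift being given by the Breuil--Kisin module of the corresponding crystalline lattice.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{rigid}
Let $B$ be a finite local $\bF$-algebra.
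\begin{enumerate}
\item An \'etale $\varphi$-module over $\fS_B[\frac1u]$, free of rank $d$, contains at most one Breuil--Kisin lattice of height $\leq h$.
\item Suppose two $G_K$-representations over $B$ have such lattices, both satisfying \eqref{galois}. Then any isomorphism between these Breuil--Kisin modules induces a $G_K$-equivariant isomorphism of the representations.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\fS_B$ we have $E^h=u^c$. For (1), let $g$ carry a basis of one lattice to a basis of another, and let $a$ be the least exponent of $u$ occurring in $g$. If $X,X'$ are the two Frobenius matrices then $\varphi(g)=X^{-1}gX'$, so $pa\geq a-c$. Since $c<p-1$ we get $a\geq0$. The same holds for $g^{-1}$.

For (2), choose corresponding bases, and let $T,T'$ be the two matrices of $\sigma\in G_K$. By \eqref{galois} they have entries in $B\otimes_{\bF_p}\cO_{\mathbb C_p^\flat}$ and are congruent modulo $u$. As $\sigma$ commutes with $\varphi$,
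$$
T-T'=X\varphi(T-T')\sigma(X)^{-1}.
$$
If $T-T'$ is divisible by $u^a$ with $a\geq1$, it is therefore divisible by $u^{pa-c}$, and $pa-c>a$. Hence $T=T'$.
\end{proof}

\begin{sub}\label{universal}
By (1) of Lemma~\ref{rigid} the closed fibre of $\cL\to\Spec R$ is a subscheme of $\Spec\bF$. This proper morphism is therefore a closed immersion. Every integral point factors through it, so it is an isomorphism. Passing to the limit over the Artinian quotients of $R$ gives a Breuil--Kisin module $\fM_R$ of height $\leq h$, free over $\fS_R$. At each integral point it specialises to the Breuil--Kisin module of that point.

Choose a basis of $\fM_R$ and set
$$
L=X^*\fS_R^d\subset\fS_R^d=\varphi^*\fM_R.
$$
This is the preimage of $E^h\fM_R$, and it contains $E^h\fS_R^d$. As $X^*$ remains injective modulo the maximal ideal of $R$, the quotient $\fS_R^d/L$ is finite free over $R$.
\end{sub}

\subsection{The Hodge filtration modulo $p$}

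\begin{sub}\label{M}
For each $\tau$ the polynomial $E_\tau=\tau(E)$ is $\prod_\kappa(u-\kappa(\pi))$, where $\kappa$ runs over the $e$ embeddings of $K$ extending $\tau$. Over $\cO[\frac1p]$, consider a tuple of full flags $\Fil_\kappa^\bullet$ in $d$-dimensional space, with $\dim\Fil_\kappa^i=d-i$. It determines the point of $\Gr_{E_\tau}$ whose completion at $u=\kappa(\pi)$ is generated by
$$
\sum_{i=0}^h(u-\kappa(\pi))^{h-i}\Fil^i_\kappa.
$$
This lattice determines the flags, and it satisfies both conditions of Definition~\ref{Y} for $D=\partial$. Following \cite{Bar24}, let $M_\tau\subset Y(E_\tau,\partial)$ be the closure over $\cO$ of the image of this product of flag varieties. It is integral and $\cO$-flat, with generic fibre of dimension $\delta$. Theorem~\ref{C} and Lemma~\ref{hironaka} give
\begin{equation}\label{MC}
M_\tau\otimes_\cO\bF=C.
\end{equation}
\end{sub}

\begin{sub}\label{kisin}
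We recall how the Hodge filtration appears in the construction of Breuil--Kisin modules \cite[\S1.2]{Kis06}. Let $\fM$ come from a lattice in a crystalline representation $V$ with weights in $[0,h]$, and let $\cO^{\operatorname{rig}}$ be the ring of functions on the open unit disc over $W(k_K)[\frac1p]$. The map
$$
\varphi^*\fM\otimes\cO^{\operatorname{rig}}\to(\varphi^*\fM/u)[\tfrac1p]\cong D_{\operatorname{crys}}(V)
$$
has a unique $\varphi$-equivariant section $\xi$. This section identifies $D_{\operatorname{dR}}(V)\otimes_KK[[u-\pi]]$ with the $E$-adic completion of $\varphi^*\fM[\frac1p]$. Under this identification the completed preimage of $E^h\fM$ is generated by $\sum_{i=0}^h(u-\pi)^{h-i}\Fil^iD_{\operatorname{dR}}(V)$.

In particular each component $L_\tau$ of the lattice from \ref{universal} has corank $\delta$, and so defines an $R$-point of $\Gr_{E_\tau}$.
\end{sub}

A factorisation of the following kind, through the special fibre of $M_\tau$, is proved in \cite{Bar24}. We include the short argument available in our range.

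\begin{proposition}\label{factor}
The reduction of each $L_\tau$ modulo $\varpi$ lies in $C(R/\varpi)$.
\end{proposition}

\begin{proof}
Let $X_0$ be the constant term of $X$. Then $p^hX_0^{-1}$ is integral. The equation
$$
\Xi=\varphi(X\,\Xi\,X_0^{-1}),\qquad\Xi=\sum_{m\geq0}\Xi_mu^m,\quad\Xi_0=1,
$$
recursively determines matrices $\Xi_m$ over $W(k_K)\otimes_{\bZ_p}R[\frac1p]$. This equation expresses $\varphi$-equivariance, so at each integral point $\Xi$ specialises to the matrix of $\xi$. The recursion shows that $\Xi_m=0$ for $0<m<p$, and that $p^{hj}\Xi_m$ is integral for $m<p^{j+1}$.

Since $u^e\in(p,E)$, the element $u^m$ is divisible by $p^{\lfloor m/e\rfloor-h+1}$ in $\fS_R/E^h$ when $m\geq p$. Suppose $p^j\leq m<p^{j+1}$ with $j\geq1$. As $p>2eh$ we have $\lfloor m/e\rfloor\geq2hp^{j-1}$. So modulo $E^h$ the term $\Xi_mu^m$ is divisible by $p$ to the power
$$
2hp^{j-1}-h(j+1)+1.
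$$
This exponent is positive and tends to infinity with $j$. Thus $\Xi$ converges modulo $E^h$ to a matrix $\overline\Xi\in\GL_d(\fS_R/E^h)$ with $\overline\Xi\equiv1$ modulo $p$.

Consider the $R$-point $\overline\Xi^{-1}L$ of $\prod_\tau\Gr_{E_\tau}$. By \ref{kisin} its specialisation at every integral point lies in the closed subscheme $\prod_\tau M_\tau$. Hence it is an $R$-point of $\prod_\tau M_\tau$. Modulo $\varpi$ it equals $L$, so the proposition follows from \eqref{MC}.
\end{proof}

\subsection{Local structure of $R$}

We can now prove the theorem from the introduction, in a more precise form. Let $x\in C^f(\bF)$ be the reduction of $(L_\tau)_\tau$ modulo the maximal ideal of $R$.

\begin{theorem}\label{main}
Suppose $p>ed(d-1)$ and $R\neq0$. Then
$$
(R/\varpi)[[z_1,\ldots,z_{fd^2}]]\cong\widehat\cO_{C^f,x}[[t_1,\ldots,t_{(f+1)d^2}]].
$$
Both $R/\varpi$ and $R$ are normal Gorenstein domains.
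\end{theorem}

\begin{proof}
We use a bar for reduction modulo the maximal ideal of $R$. The basis chosen in \ref{universal} gives a basis $\overline\beta$ of $\overline\fM/u$. Let $R'$ be the ring classifying local maps from $R/\varpi$ to Artin local $\bF$-algebras $B$ with residue field $\bF$, together with a $k_K\otimes_{\bF_p}B$-basis $\beta$ of $\fM_B/u$ lifting $\overline\beta$. It is a power series ring in $fd^2$ variables over $R/\varpi$, so
$$
\dim R'=d^2+f(\delta+d^2).
$$
Let $\widetilde C\to C$ be the $\GL_d$-torsor of bases of the rank $d$ bundle $L/uL$. Then $\widetilde C^f$ is normal and Gorenstein of dimension $f(\delta+d^2)$.

Given a $B$-point of $R'$, lift $\beta$ to a basis of $\fM_B$. The columns of the resulting matrix $X^*$ span a lattice $L_B$, and they give a basis of $L_B/uL_B$. A change of basis by $g$ replaces $X^*$ by $\varphi(g)^{-1}X^*g$. Now $\varphi(g)$ is constant modulo $u^p$, and $u^p\fS_B^d\subset uL_B$. This has two consequences. First, $L_B$ and the basis of $L_B/uL_B$ depend only on $\beta$. Second, $L_B$ differs by a constant matrix from the base change of the lattice in Proposition~\ref{factor}, so it lies in $C^f(B)$, as $C$ is $\GL_d$-stable. We obtain a local homomorphism
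$$
\widehat\cO_{\widetilde C^f,\widetilde x}\to R'
$$
for an $\bF$-point $\widetilde x$ above $x$.

We claim that its relative tangent space has dimension $\leq d^2$. Let $B=\bF[t]/t^2$, and take a $B$-point of $R'$ whose image in $\widetilde C^f$ is constant. Choose a basis of $\fM_B$ lifting both $\beta$ and the basis of $\overline\fM$. Constancy means that $X^*=\overline X^*(1+tQ)$ with $Q\in u\Mat_d(\fS_\bF)$. Thus $X=(1-tQ)\overline X$. Changing the basis by $1+tQ'$, with $Q'\in u\Mat_d(\fS_\bF)$, replaces $Q$ by
$$
Q+Q'-\overline X\varphi(Q')\overline X^{-1}.
$$
Since $c<p-1$, the operator $Q'\mapsto\overline X\varphi(Q')\overline X^{-1}$ strictly increases the $u$-adic order on $u\Mat_d(\fS_\bF)$. So we can choose $Q'$ to make this expression zero.

Hence there is an isomorphism $\fM_B\cong\overline\fM\otimes_\bF B$ which is the identity modulo $t$ and which takes $\beta$ to $\overline\beta$. Both sides satisfy \eqref{galois}. By (2) of Lemma~\ref{rigid} we obtain a $G_K$-equivariant isomorphism $V_B\cong V_\bF\otimes_\bF B$. Our $B$-point therefore differs from the constant one only in the framing. There are $|\bF|^{d^2}$ framings lifting that of $V_\bF$, and this proves the claim.

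The claim gives a surjection
$$
\widehat\cO_{\widetilde C^f,\widetilde x}[[t_1,\ldots,t_{d^2}]]\to R'.
$$
The source is a normal domain, since $\widetilde C^f$ is normal and excellent. It has the same dimension as $R'$, so the surjection is an isomorphism. This proves the first assertion. By faithfully flat descent $R/\varpi$ is a normal Gorenstein domain. As $\varpi$ is not a zero divisor in the local ring $R$, the same is true of $R$.
\end{proof}

\subsection{Final remarks}

\begin{remark}
Part (1) of Lemma~\ref{rigid} does not use \eqref{galois}. The argument of \ref{universal} therefore also shows that Kisin's resolution of $\Spec R$, defined using all Breuil--Kisin lattices of height $\leq h$, is $\Spec R$ itself. So Theorem~\ref{main} proves its normality.

If every component of $x$ has type $\nu^\circ$ then Proposition~\ref{strata} shows that $R$ is formally smooth over $\cO$. The next example shows that singular rings occur in every dimension.
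\end{remark}

\begin{example}\label{nilcone}
Let $K/\bQ_p$ be ramified quadratic, so that $c=2h$. Let $V_\bF$ be the reduction of $\bigoplus_{i=0}^h\chi_i$, where $\chi_i$ is a crystalline character with weights $i$ and $h-i$ at the two embeddings. Then $R\neq0$ and $x=u^h\Lambda$.

Let $\mathcal N$ be the variety of nilpotent $d\times d$ matrices. The map $N\mapsto u^h\exp(N/u)\Lambda$ is a closed immersion of $\mathcal N$ into the big open cell of the affine Grassmannian centred at $x$. These lattices are stable under $u^2\partial$. For regular $N$ they have type $\nu^\circ$, as one sees by taking the $h$-th symmetric power of the case $d=2$. So the image lies in $C$. It is open in $C$ because $\dim\mathcal N=d(d-1)=\delta$. Thus, up to formal variables, $R/\varpi$ is the completion of the nilpotent cone at its vertex.
\end{example}

\end{document}
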